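\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\rm{(\arabic*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
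\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}

\title{Calabi--Yau surfaces in positive characteristic, finite fields, and the cone conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Morrison--Kawamata--Totaro cone conjecture for klt Calabi--Yau pairs of dimension two over every algebraically closed field of positive characteristic. Over the algebraic closure of a finite field, we show that the nef cone has a rational polyhedral fundamental domain without any assumption on the singularities of the pair.

The main step is valid in all dimensions: on a log smooth klt Calabi--Yau pair in positive characteristic, the very ample classes of bounded degree form finitely many orbits under the automorphisms of the variety. It is obtained by bounding heights with the trace of Frobenius and then counting over a finite field. No Torelli theorem and no lifting to characteristic zero is used.
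\end{abstract}

\tableofcontents

\section{Introduction}

The aim of this article is to carry an idea from the theory of Cremona groups over to the cone conjecture. The idea underlies the work of Genevois, Lonjou and Urech \cite{GLU}: over a finite field, the rational points of a surface and of its successive blow-ups form a \emph{locally finite} forest, so that a bounded amount of birational data can be chosen in only finitely many ways. The cone conjecture predicts finiteness over arbitrary fields, where such counting is not available. We will see that, in positive characteristic, the Calabi--Yau condition makes it available again.

\paragraph{The cone conjecture.}
A \emph{klt Calabi--Yau pair} $(Y,\Delta)$ consists of a normal projective variety $Y$ and an effective $\R$-divisor $\Delta$ such that $(Y,\Delta)$ is Kawamata log terminal and $K_Y+\Delta$ is numerically trivial. The conjecture of Morrison \cite{Mor} and Kawamata \cite{Kaw}, extended to pairs by Totaro \cite{Tot}, asserts that the cone $\Nef^e(Y)$ of effective nef classes is rational polyhedral up to the action of $\Aut(Y,\Delta)$. (Its second half, about the movable cone, is the same statement in dimension two.) Our main result is the following.

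\begin{theorem}\label{thm:main}
Let $(Y,\Delta)$ be a klt Calabi--Yau pair of dimension two over an algebraically closed field of characteristic $p>0$. Then $\Aut(Y,\Delta)$ acts on $\Nef^e(Y)$ with a rational polyhedral fundamental domain.
\end{theorem}

Over the complex numbers, this is Totaro's theorem \cite{Tot}, which builds on \cite{Ste, Nam, Kaw} and was extended to non-closed fields of characteristic zero in \cite{Xu, MS}. In positive characteristic, the conjecture has been proved for abelian varieties by Prendergast-Smith \cite{Pre}, for K3 surfaces in odd characteristic by Lieblich and Maulik \cite{LM}, and for Enriques surfaces by Wang \cite{Wan} in odd characteristic and by Brandhorst, Martin and Schnieders \cite{BMS} in general. We refer to \cite{BMS} for a fuller account. These results concern smooth varieties without boundary. To our knowledge, the conjecture for pairs, and already for singular surfaces with $\Delta=0$, was open in positive characteristic.

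The difficult case in Totaro's proof is treated by passing to a cyclic cover, birational to a K3 or an abelian surface, where Hodge theory produces automorphisms. In characteristic $p$ this cover may be inseparable. Our argument uses no cover, works for all primes, and recovers the known cases of smooth surfaces along the way. It has the usual consequences:

\begin{corollary}\label{cor:main}
Let $(Y,\Delta)$ be as in Theorem~\ref{thm:main}. The image of $\Aut(Y,\Delta)$ in $\GL(N^1(Y))$ is finitely presented. Up to the action of $\Aut(Y,\Delta)$, the surface $Y$ has finitely many contractions and finitely many curves of negative self-intersection.
\end{corollary}

\paragraph{Finite fields.}
Suppose that a surface $X$ over $\F_q$ is the blow-up of $n$ rational points of the plane. There may be infinitely many birational morphisms $X\to\p^2$, but each of them is recorded by $n$ vertices of the rational blow-up forest of \cite{GLU}. As this forest is locally finite, most of these morphisms differ by automorphisms of $X$. Thus automorphisms are produced by the pigeonhole principle. (Finiteness of the sets of rational points on iterated blow-ups had also been used by Oguiso \cite{Ogu}, to study automorphism groups of non-rational surfaces.) Counting polarisations instead of morphisms to the plane, we obtain the following statement, where $\Nef^+(Y)$ is the convex hull of the rational nef classes.

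\begin{theorem}\label{thm:finite}
Let $Y$ be a normal projective surface over $\Fbar$, and let $\Delta$ be an effective $\R$-divisor such that $K_Y+\Delta$ is $\R$-Cartier and numerically trivial. Then $\Aut(Y,\Delta)$ acts on $\Nef^+(Y)$ with a rational polyhedral fundamental domain. The same holds for $\Aut(Y)$ whenever $Y$ is smooth and $-K_Y$ is pseudo-effective.
\end{theorem}

Over $\mathbb{C}$, this fails for the blow-up of nine very general points of the plane \cite{Tot}. See \cite{Li, LSX} for versions of the conjecture beyond the klt case over $\mathbb{C}$.

\paragraph{Polarisations.}
Over a finitely generated field of characteristic $p$, the blow-up forest is in general not locally finite, but there are only finitely many points of bounded height. So the pigeonhole principle still applies, provided that all the projective models of a given degree of our variety have bounded height. We prove that this is the case for log smooth klt Calabi--Yau pairs of any dimension, and deduce:

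\begin{theorem}\label{thm:pol}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field of characteristic $p>0$. Assume that $K_X+\Delta\sim_\Q 0$ for some $\Q$-divisor $\Delta$, possibly zero, with simple normal crossing support and coefficients in $[0,1)$. Then, for every $d$, the numerical classes of very ample divisors $L$ with $L^n\leq d$ form finitely many $\Aut(X)$-orbits.
\end{theorem}

In characteristic zero, finiteness results of this kind are due to Sterk \cite{Ste} for K3 surfaces, to Szendr\H{o}i \cite{Sze} for Calabi--Yau threefolds, and to Serebrennikov \cite{Ser} in all dimensions.

\begin{remark}
The height bound is a semipositivity statement, and its proof adapts known techniques. Sections are produced from the trace of Frobenius and Castelnuovo--Mumford regularity as in \cite{Kee, Sch}, and in a relative setting as in \cite{Pat, Eji}. The device of bounding an optimal twist in terms of itself goes back to Viehweg, see \cite{PS}. Perturbing the boundary by a divisor of large slope is used in characteristic zero in \cite{CP}. In Section~\ref{sec:CY}, the reduction to a terminal model and the division into three cases are Totaro's \cite{Tot}, and the first two cases are handled with his geometric ingredients. The third case is where Theorem~\ref{thm:pol} is needed.
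\end{remark}

\subsection*{Outline of the article}
Section~\ref{sec:prelim} collects the results that we quote. In Section~\ref{sec:pol} we count polarisations, first over finite fields and then, after bounding heights, in the setting of Theorem~\ref{thm:pol}. In Section~\ref{sec:construction} we turn finiteness of polarisations on a surface into a fundamental domain and prove Theorem~\ref{thm:finite}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:CY}, and Corollary~\ref{cor:main} in Section~\ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. Varieties are geometrically integral and are defined over $k$ unless stated otherwise. A curve on a surface is irreducible and reduced.

\subsection{Cones}

For a projective variety $Y$, let $N^1(Y)$ be the lattice of Cartier divisors modulo numerical equivalence. Inside $N^1(Y)_\R$ we have the open ample cone $\Amp(Y)$, its closure $\Nef(Y)$, and the subcones $\Nef^+(Y)$ and $\Nef^e(Y)$. The latter is the intersection of $\Nef(Y)$ with the convex cone generated by effective Cartier divisors. A \emph{fundamental domain} for a group $G\leq \Aut(Y)$ always refers to the image $G^*$ of $G$ in $\GL(N^1(Y))$.

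\begin{definition}
A subgroup $G\leq\Aut(Y)$ is of \emph{polyhedral type} if there is a rational polyhedral cone $\Pi\subset\Nef(Y)$ such that $\Amp(Y)\subset G\cdot\Pi$.
\end{definition}

\begin{theorem}[{\cite[4.1, 4.14 and 4.15]{Loo}}]\label{thm:Loo}
If $G$ is of polyhedral type, then it acts on $\Nef^+(Y)$ with a rational polyhedral fundamental domain, and $G^*$ is finitely presented.
\end{theorem}

For a smooth projective surface $X$, let $\mathcal{C}$ be the component of $\{x\in N^1(X)_\R\mid x^2>0\}$ containing the ample classes, and let $O^+$ be the group of isometries of the lattice $N^1(X)$ that preserve $\mathcal{C}$. Reduction theory gives:

\begin{theorem}[{\cite[Chapter II]{AMRT}}]\label{thm:Ash}
There is a rational polyhedral cone $\Sigma\subset\overline{\mathcal{C}}$ such that $\mathcal{C}\subset O^+\cdot\Sigma$.
\end{theorem}

\subsection{Surfaces}

We use the Zariski decomposition and the classification of surfaces as in \cite{Bad}.

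\begin{lemma}\label{lem:basic}
Let $X$ be a smooth projective surface with $-K_X$ pseudo-effective.
\begin{enumerate}
\item The self-intersections of the curves of $X$ are bounded below.
\item Every ample divisor $L$ satisfies $0\leq -K_X\cdot L\leq 3L^2$.
\item For every $d$ there is $a\geq1$ such that $aL$ is very ample for all ample divisors $L$ with $L^2\leq d$.
\end{enumerate}
\end{lemma}

\begin{proof}
A curve $C$ outside the negative part of $-K_X$ has $K_X\cdot C\leq 0$, so $C^2\geq-2$ by adjunction. This gives (1). By Mori's cone theorem \cite[Theorem~1.24]{KM}, the divisor $K_X+3L$ is nef, which gives (2). So the divisors in (3) have finitely many Hilbert polynomials. In every characteristic, an ample divisor on a smooth surface has a very ample multiple that depends only on its Hilbert polynomial (\cite{MM}, \cite[Theorem~2.1.2]{Kol85}).
\end{proof}

\begin{theorem}[Abundance, \cite{Tan}]\label{thm:abundance}
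Let $X$ be a smooth projective surface and $\Delta$ an $\R$-divisor with coefficients in $[0,1]$. If $K_X+\Delta$ is nef, then it is semi-ample.
\end{theorem}

For the following facts we refer to \cite[Chapter~2]{Kol13} and \cite{Tan}. Let $(Y,\Delta_Y)$ be a normal surface with an effective $\R$-divisor such that $K_Y+\Delta_Y$ is $\R$-Cartier. On the minimal resolution $\pi\colon X\to Y$, the divisor $\Delta$ defined by $K_X+\Delta=\pi^*(K_Y+\Delta_Y)$ is effective. Assume that the pair is klt. Then $Y$ is $\Q$-factorial, and only finitely many exceptional divisors over $Y$ have discrepancy $\leq0$. Hence, after finitely many blow-ups of points where $\Delta$ has multiplicity $\geq1$, we reach a \emph{terminal model}: a smooth surface with an effective crepant boundary, with coefficients in $[0,1)$, over which every exceptional divisor has positive discrepancy.

\subsection{Hilbert points}\label{sec:Hilb}

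Let $V\subset\p^\nu$ be a variety of dimension $n$ and degree at most $\delta$, over any field. Recall that $V$ is the common zero set of the forms of degree $\delta$ vanishing on it, and that $\nu\leq \delta+n-1$ if $V$ lies in no hyperplane. Such varieties form a bounded family, so their regularity is bounded:

\begin{theorem}[\cite{Kle}]\label{thm:reg}
There is $j=j(n,\delta)\geq1$ such that $H^0(\p^\nu,\cO(j))\to H^0(V,\cO(j))$ is onto for every such $V$.
\end{theorem}

Let $Z(n,\delta)$ be the disjoint union, over $\nu\leq\delta+n-1$, of all the Grassmannians of subspaces of the space of forms of degree $\delta$ in $\nu+1$ variables. It is defined over $\F_p$, and each component carries an action of the corresponding group $\GL_{\nu+1}$.

Let $A$ be a very ample divisor on an $n$-dimensional variety $X$, with $A^n\leq\delta$. A basis of $H^0(X,A)$ gives an embedding of $X$. The forms of degree $\delta$ vanishing on its image define a point of $Z(n,\delta)$, which we call a \emph{Hilbert point} of $A$. A change of basis moves this point within its orbit. Since a Hilbert point determines the embedded variety, we have:

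\begin{fact}\label{fact:Hilb}
If two very ample divisors $A,A'$ on $X$ have Hilbert points in the same orbit, then $g^*A'\sim A$ for some $g\in\Aut(X)$.
\end{fact}

Orbits can be separated by finitely many functions:

\begin{lemma}\label{lem:Ros}
There are a partition of $Z(n,\delta)_{\Fbar}$ into finitely many invariant locally closed subvarieties $Z_\alpha$, and morphisms $\psi_\alpha\colon Z_\alpha\to\mathbb{A}^{m_\alpha}$ over $\Fbar$, such that the non-empty fibres of $\psi_\alpha$ on $Z_\alpha(k)$ are the orbits.
\end{lemma}

\begin{proof}
By Rosenlicht's theorem \cite{Ros}, a variety with an action of a connected algebraic group has a dense invariant open subset with a geometric quotient. After shrinking, the quotient is affine. Noetherian induction gives the $Z_\alpha$ and $\psi_\alpha$. The action map $\GL_{\nu+1}\times Z_\alpha\to Z_\alpha\times_{\mathbb{A}^{m_\alpha}}Z_\alpha$ is surjective, so it is surjective on $k$-points.
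\end{proof}

\section{Finiteness of polarisations}\label{sec:pol}

\subsection{Finite fields}

We start with the case where counting suffices.

\begin{proposition}\label{prop:finite}
Let $X$ be a smooth projective surface over $\Fbar$ with $-K_X$ pseudo-effective, and let $\Delta$ be either zero or an effective $\R$-divisor with $K_X+\Delta\equiv0$. For every $d$, the ample classes $L\in N^1(X)$ with $L^2\leq d$ form finitely many $\Aut(X,\Delta)$-orbits.
\end{proposition}

\begin{proof}
Choose $\F_q$ over which $X$, the components $\Delta_i$ of $\Delta$, and divisors representing a basis of $N^1(X)$ are defined. Then each class in the statement is represented by a divisor $L$ over $\F_q$. By Lemma~\ref{lem:basic}, a fixed multiple $aL$ is very ample, and $\Delta\cdot L\leq3d$. So $|aL|$ embeds $X$, over $\F_q$, in a projective space of bounded dimension, and the images of $X$ and of the $\Delta_i$ have bounded degree. These images are cut out by forms of bounded degree with coefficients in $\F_q$, so there are finitely many possibilities for them. Two classes giving the same images differ by an automorphism of $X$ that preserves every $\Delta_i$.
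\end{proof}

\subsection{Heights}\label{sec:heights}

In this section, $k_0$ is an algebraically closed field of characteristic $p$, and $\K$ is the function field of a smooth projective curve $B$ over $k_0$. A $\K$-point of a Grassmannian extends to a morphism from $B$. Its \emph{height} is the degree of the pull-back of the Pl\"ucker line bundle.

Let $X$ be a smooth projective variety of dimension $n\geq1$ over $\K$. Let $\Delta$ be a $\Q$-divisor on $X$ whose components, and all their intersections, are smooth over $\K$ of the expected dimension. We assume that the coefficients of $\Delta$ lie in $[0,1-\eta]$ for some $0<\eta\leq1$, and that $r\Delta$ is integral and $r(K_X+\Delta)\sim0$ for some $r\geq1$. We fix an integer $d\geq1$ and put
\[
\varepsilon=\frac{\eta}{2d}\leq\frac12,\qquad a=(n+2)\cdot j\big(n,(n+2)^nd\big),\qquad \delta=a^nd,
\]
where $j(\cdot,\cdot)$ is given by Theorem~\ref{thm:reg}. Note that $a$ and $\delta$ depend only on $n$ and $d$. The goal of the section is to prove:

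\begin{proposition}\label{prop:height}
There is a constant $h$ such that, for every very ample divisor $L$ on $X$ with $L^n\leq d$, the divisor $aL$ has a Hilbert point in $Z(n,\delta)(\K)$ of height at most $h$.
\end{proposition}

\paragraph{A model.}
We make the following choices once and for all, independently of $L$. Let $f\colon\cX\to B$ be a morphism from a normal projective $k_0$-variety, with generic fibre $X$. Let $b\in B$ be a closed point and $F=f^*b$. Let $K_\cX$ be the divisor of a non-zero rational $(n+1)$-form $\omega$ on $\cX$. Its restriction to $X$ is a canonical divisor, which we take as $K_X$.

All spaces of sections are regarded as subspaces of the field $\K(X)=k_0(\cX)$. If a Weil divisor $\cD$ on $\cX$ restricts to $D$ on $X$, then $f_*\cO(\cD)$ is a vector bundle on $B$ with generic fibre $H^0(X,D)$. In particular, every element of $H^0(X,D)$ has a non-zero $\K$-multiple in $H^0(\cX,\cD+cF)$ for some $c\geq0$. We can therefore fix $c\geq 0$ and
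\[
\theta\in H^0(\cX,-rK_\cX+cF)\quad\text{whose zero divisor on $X$ is }r\Delta.
\]
We also fix $t\in\K$ whose only pole is at $b$, of an order $\gamma$ prime to $p$. Then $t\notin\K^p$. Hence, for every power $Q=p^e$, the elements $1,t,\dots,t^{Q-1}$ form a basis of $\K$ over $\K^Q$.

\paragraph{The trace of Frobenius.}
Let $\Fr$ denote the absolute Frobenius. The $e$-th iterate of the Cartier operator on top forms sends $w\omega$ to $\Phi_e(w)\omega$, for an additive map $\Phi_e\colon\K(X)\to\K(X)$. It has the following standard properties \cite[Section~1.3]{BK}, where $Q=p^e$.
\begin{enumerate}[(T1)]
\item $\Phi_e(y^Qw)=y\,\Phi_e(w)$ for all $y,w\in\K(X)$.
\item For every Weil divisor $\cD$ on $\cX$, the map $\Phi_e$ sends $\cO(Q\cD+(1-Q)K_\cX)$ into $\cO(\cD)$.
\item Let $x$ be a regular point of $\cX$, with local ring $(\cO_x,\mathfrak{m})$, and let $w\in\cO_x$ lie outside the ideal $\mathfrak{m}^{[Q]}$ generated by the $Q$-th powers of the elements of $\mathfrak m$. Then $\Phi_e$ maps $w\cdot\cO(Q\cD+(1-Q)K_\cX)_x$ onto $\cO(\cD)_x$.
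\end{enumerate}
Property (T2) is checked on the smooth locus, which suffices as $\cX$ is normal. Property (T3) holds because $w$ is part of a basis of the free module $\Fr^e_*\cO_x$, and the trace generates the dual of this module over $\Fr^e_*\cO_x$.

\medskip
Let $L$ be very ample on $X$ with $L^n\leq d$, and let $s\in H^0(X,mL)$ be non-zero, where $m\geq1$. For $Q=p^e$ we put
\[
u=\lfloor Q/r\rfloor,\qquad v=\lfloor\varepsilon Q/m\rfloor,\qquad \kappa=1-Q+ur.
\]
The integer $\kappa$ lies between $2-r$ and $1$. For a divisor $D$ on $X$, define
\[
M_e(D)=QD-vmL+\kappa K_X,\qquad U_e(D)=\Phi_e\big(\theta^us^v\,H^0(X,M_e(D))\big).
\]
Multiplication by $\theta^us^v$ sends $\cO(M_e(D))$ into $\cO(QD+(1-Q)K_X)$. So, by (T1) and (T2), $U_e(D)$ is a $\K$-subspace of $H^0(X,D)$, and
\begin{equation}\label{eq:module}
U_e(D)\cdot H^0(X,D')\subset U_e(D+D').
\end{equation}

\begin{lemma}\label{lem:trace}
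With this notation:
\begin{enumerate}
\item $(n+2)L+T$ is very ample for every numerically trivial divisor $T$;
\item $U_e(aL)=H^0(X,aL)$ for all large enough $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a local statement. It is here that the hypothesis $\eta>0$ is used.

\begin{claim}\label{claim:onto}
For every $D$, the morphism $\Fr^e_*\cO_X(M_e(D))\to\cO_X(D)$ given by $w\mapsto\Phi_e(\theta^us^vw)$ is surjective.
\end{claim}

\noindent
Let $x$ be a closed point of $X$. Choose regular parameters $x_1,\dots,x_n$ at $x$ that include equations of the components of $\Delta$ through $x$. A local equation of the zero divisor of $\theta^us^v$ is $x_1^{a_1}\cdots x_n^{a_n}s_x^v$, where $s_x$ is a local equation of the zero divisor of $s$, and $a_i\leq ur(1-\eta)\leq(1-\eta)Q$. If it belonged to $\mathfrak{m}^{[Q]}=(x_1^Q,\dots,x_n^Q)$, we would have
\[
s_x^v\in(x_1^{Q-a_1},\dots,x_n^{Q-a_n}),
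\]
so $s_x^v$ would have order at least $\eta Q$. On the other hand, the order of $s_x$ is at most the multiplicity of the zero divisor of $s$ at a geometric point above $x$. This is at most its degree $mL^n$, because $L$ is very ample. So $s_x^v$ has order at most $vmd\leq\eta Q/2$, a contradiction. The claim now follows from (T3).

\medskip\noindent
Let $\mathcal{G}=\Fr^e_*\cO_X(M_e((n+1)L+T))$, a coherent sheaf on $X$. For $1\leq i\leq n$, the projection formula gives
\[
H^i(X,\mathcal{G}(-iL))=H^i\big(X,\,(Q(n+1-i)-vm)L+QT+\kappa K_X\big).
\]
The coefficient of $L$ is at least $Q/2$, the divisor $QT$ is nef, and $\kappa$ takes finitely many values. By Fujita's vanishing theorem, valid in every characteristic \cite[1.4.35 and 1.4.36]{Laz}, these groups vanish for large $e$. Then $\mathcal{G}$ is $0$-regular with respect to $L$, hence globally generated. By Claim~\ref{claim:onto}, the linear system $U_e((n+1)L+T)$ has no base point. By \eqref{eq:module}, the system $U_e((n+2)L+T)$ contains the product of a base-point-free system with a very ample one, so it embeds $X$. This proves (1).

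For $T=0$, the embedding given by $U=U_e((n+2)L)$ has degree at most $(n+2)^nd$. Let $j=a/(n+2)$. By Theorem~\ref{thm:reg}, the products of $j$ elements of $U$ span $H^0(X,aL)$. By \eqref{eq:module}, they lie in $U_e(aL)$. This proves (2).
\end{proof}

\paragraph{Slopes.}
Let $L$ be very ample with $L^n\leq d$, and let $\cL$ be the closure of the divisor $L$ in $\cX$. For $m\geq1$, let $\sigma_m$ be the largest integer such that $H^0(\cX,m\cL-\sigma_mF)\neq0$. Let $\tau$ be the largest integer such that $H^0(\cX,a\cL-\tau F)$ spans $H^0(X,aL)$ over $\K$. These integers exist because the $f_*\cO(m\cL)$ are non-zero vector bundles on $B$. The next lemma is the heart of the article. Its point is that the constant does not depend on $L$.

\begin{lemma}\label{lem:slopes}
For every $m\geq1$, we have
\[
\frac{\sigma_m}{m}-\frac{\tau}{a}\leq C,\qquad\text{where } C=\frac{c/r+\gamma+1}{\varepsilon}.
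\]
\end{lemma}

\begin{proof}
Choose a non-zero $s\in H^0(\cX,m\cL-\sigma_mF)$, and use the notation above for this $s$. Write $Qa-vm=\ell a+i$ with $0\leq i<a$, so that $M_e(aL)=\ell aL+iL+\kappa K_X$.

\begin{claim}\label{claim:span}
There is an integer $c'$, independent of $e$, such that $H^0(X,M_e(aL))$ is spanned over $\K$ by
\[
W_e=H^0\big(\cX,\,(Qa-vm)\cL+\kappa K_\cX-(\ell\tau-c')F\big).
\]
\end{claim}

\noindent
There are finitely many possible pairs $(i,\kappa)$. For each of them, the graded module $\bigoplus_{l\geq0}H^0(X,laL+iL+\kappa K_X)$ is finitely generated over $\Sym H^0(X,aL)$, since $aL$ is very ample. Choose homogeneous generators of all these modules, of degrees at most $l_0$. After rescaling, there is $c''$ such that each generator of degree $l$ lies in $H^0(\cX,(la+i)\cL+\kappa K_\cX+c''F)$. The space $H^0(X,M_e(aL))$ is spanned by the products of a generator of some degree $l\leq l_0$ with $\ell-l$ elements of $H^0(\cX,a\cL-\tau F)$. So $c'=c''+l_0|\tau|$ works.

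\medskip\noindent
Let $w\in W_e$ and $0\leq l<Q$. Since $t^l\in H^0(\cX,\gamma QF)$, adding up the divisors gives
\[
t^l\theta^us^vw\in H^0\big(\cX,\,Qa\cL+(1-Q)K_\cX-y_eF\big),
\]
where
\[
y_e=v\sigma_m+\ell\tau-c'-uc-\gamma Q.
\]
By (T2), the element $\Phi_e(t^l\theta^us^vw)$ lies in $H^0(\cX,a\cL-\lfloor y_e/Q\rfloor F)$. By Claim~\ref{claim:span}, the elements $t^lw$ span $H^0(X,M_e(aL))$ over $\K^Q$. So, by (T1), the elements $\Phi_e(t^l\theta^us^vw)$ span $U_e(aL)$ over $\K$. For large $e$, this space is $H^0(X,aL)$ by Lemma~\ref{lem:trace}. The definition of $\tau$ now gives
\[
\tau\geq\lfloor y_e/Q\rfloor\geq y_e/Q-1.
\]
As $e\to\infty$, we have $v/Q\to\varepsilon/m$, $\ell/Q\to1-\varepsilon/a$, $u/Q\to1/r$ and $c'/Q\to0$. In the limit,
\[
\tau\geq\varepsilon\,\frac{\sigma_m}{m}+\Big(1-\frac{\varepsilon}{a}\Big)\tau-\frac{c}{r}-\gamma-1,
\]
which is the desired inequality.
\end{proof}

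\begin{proof}[Proof of Proposition~\ref{prop:height}]
Choose a $\K$-basis of $H^0(X,aL)$ inside $H^0(\cX,a\cL-\tau F)$. The monomials of degree $\delta$ in this basis define a morphism
\[
\cO_B^{\oplus R}\longrightarrow f_*\cO(\delta a\cL-\delta\tau F),
\]
where $R$ is bounded in terms of $n$ and $\delta$. Its image $\mathcal{E}$ is a vector bundle of rank at most $R$. Its kernel at the generic point of $B$ is a Hilbert point of $aL$, and the height of this point is $\deg\mathcal{E}$.

Let $y=\lfloor\delta aC\rfloor+1$. By Lemma~\ref{lem:slopes}, we have $\delta\tau+y>\sigma_{\delta a}$, so $H^0(B,\mathcal{E}(-yb))=0$. The Riemann--Roch theorem on $B$ gives $\deg\mathcal{E}\leq R\,(y+g(B))$, where $g(B)$ is the genus. This bound does not depend on $L$.
\end{proof}

\subsection{From heights to finiteness}

Let $\K\subset k$ now be a finitely generated extension of $\F_p$, with transcendence basis $t_1,\dots,t_\mu$. For each $i$, let $k_i$ be the algebraic closure in $k$ of the field generated by the $t_j$ with $j\neq i$. The compositum $\K_i=k_i\K$ is the function field of a smooth projective curve $B_i$ over $k_i$. For $w\in\K$, let $\deg_i(w)$ be the degree of $w$ as a rational function on $B_i$. The following version of Northcott's property is our substitute for local finiteness.

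\begin{lemma}\label{lem:Northcott}
For every $H$, only finitely many $w\in\K$ satisfy $\deg_i(w)\leq H$ for all $i$.
\end{lemma}

\begin{proof}
Let $m=[\K:\F_p(t_1,\dots,t_\mu)]$, and let $\Psi\in\F_p[t_1,\dots,t_\mu,T]$ be an irreducible polynomial vanishing at $T=w$. Its degree in $T$ is between $1$ and $m$. In $k_i[t_i,T]$, it splits into at most $m$ irreducible factors, counted with multiplicity. They are conjugate, so they have the same degree in $t_i$. One of them vanishes at $T=w$. Its degree in $t_i$ is $0$ if $w\in k_i$, and is $[k_i(t_i,w):k_i(w)]\leq\deg_i(w)$ otherwise. So $\Psi$ has degree at most $mH$ in each $t_i$. As $\F_p$ is finite, there are finitely many such polynomials.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pol}]
We may assume that $n\geq1$. Let $d'=(n+2)^nd$, and let $a,\delta$ be the integers attached to $n$ and $d'$ in Section~\ref{sec:heights}. Choose a finitely generated field $\K\subset k$ over which the following are defined: the variety $X$, the components of $\Delta$, a linear equivalence $r(K_X+\Delta)\sim0$, divisors representing a basis of $N^1(X)$, and the data $Z_\alpha,\psi_\alpha$ given by Lemma~\ref{lem:Ros} for $Z(n,\delta)$.

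Let $L_0$ be very ample with $L_0^n\leq d$. The class of $(n+2)L_0$ is represented by a divisor $L$ defined over $\K$. By Lemma~\ref{lem:trace}(1), applied to the base change of $X$ to a rational function field in one variable over $k$, the divisor $L$ is very ample. It is therefore enough to show that the classes of very ample divisors $L$ over $\K$ with $L^n\leq d'$ lie in finitely many orbits.

Let $z\in Z(n,\delta)(\K)$ be a Hilbert point of $aL$. It lies in some $Z_\alpha$, and $\psi_\alpha(z)\in\K^{m_\alpha}$. For each $i$, Proposition~\ref{prop:height} over $\K_i$ gives a Hilbert point $z_i$ of $aL$, defined over $\K_i$, whose height is at most a constant $h_i$ independent of $L$. As $z_i$ is in the orbit of $z$, we have $z_i\in Z_\alpha$ and $\psi_\alpha(z_i)=\psi_\alpha(z)$.

The varieties $Z_\alpha$ are covered by finitely many open sets on which the coordinates of $\psi_\alpha$ are quotients of forms in the Pl\"ucker coordinates, with non-vanishing denominators. These forms have coefficients in $\Fbar\subset k_i$ and degrees at most some $m$. Hence each coordinate $w$ of $\psi_\alpha(z)$ satisfies $\deg_i(w)\leq mh_i$ for all $i$. By Lemma~\ref{lem:Northcott}, the pair $(\alpha,\psi_\alpha(z))$ takes finitely many values as $L$ varies. By Lemma~\ref{lem:Ros} and Fact~\ref{fact:Hilb}, two divisors $L$ with the same value have classes in the same $\Aut(X)$-orbit.
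\end{proof}

\section{Fundamental domains}

\subsection{Main construction}\label{sec:construction}

We first pass from polarisations to cones, by cutting the cone of Theorem~\ref{thm:Ash} into chambers. The argument is in the spirit of Sterk's \cite{Ste}.

\begin{proposition}\label{prop:criterion}
Let $X$ be a smooth projective surface with $-K_X$ pseudo-effective, and let $G\leq\Aut(X)$. Assume that, for every $d$, the ample classes $L\in N^1(X)$ with $L^2\leq d$ form finitely many $G$-orbits. Then $G$ is of polyhedral type.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basic}, there is $\beta$ such that $C^2\geq-\beta$ for every curve $C$. Let $\mathcal{R}$ be the set of $\xi\in N^1(X)$ with $-\beta\leq\xi^2<0$. It is $O^+$-invariant. Let $\Sigma$ be as in Theorem~\ref{thm:Ash}. We may assume that it has non-empty interior.

\begin{claim}
Only finitely many $\xi\in\mathcal{R}$ take both positive and negative values on $\Sigma$.
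\end{claim}

\noindent
Fix finitely many integral generators of $\Sigma$. For such a $\xi$, two of them, $v$ and $w$, satisfy $x:=\xi\cdot v>0>y:=\xi\cdot w$. They are not proportional, so they span a plane of signature $(1,1)$, and $v\cdot w>0$. Write $\xi=\xi'+\xi''$, with $\xi'$ in this plane and $\xi''$ in its orthogonal complement, which is negative definite. We have
\[
\xi'^2=\frac{2(v\cdot w)xy-w^2x^2-v^2y^2}{(v\cdot w)^2-v^2w^2}\leq-\frac{2(v\cdot w)\,|xy|}{(v\cdot w)^2-v^2w^2}<0.
\]
Since $\xi'^2+\xi''^2\geq-\beta$, both $|xy|$ and $-\xi''^2$ are bounded. As $x$ and $y$ are non-zero integers, $\xi'$ and $\xi''$ are bounded. This proves the claim.

\medskip\noindent
Cutting $\Sigma$ along the corresponding hyperplanes, we write it as a union of rational polyhedral cones $\Sigma_1,\dots,\Sigma_l$ with non-empty interior, on which no element of $\mathcal{R}$ changes sign. Call \emph{cells} the cones $g\Sigma_j$ with $g\in O^+$. They cover $\mathcal{C}$.

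A cell containing an ample class lies in $\Nef(X)$. Indeed, a curve of negative self-intersection is positive on this class and does not change sign on the cell, while the other curves are non-negative on all of $\overline{\mathcal{C}}$. So $\Amp(X)$ is covered by the cells contained in $\Nef(X)$.

Fix an integral point $L_j$ in the interior of each $\Sigma_j$. If $g\Sigma_j\subset\Nef(X)$, then $gL_j$ is an ample class with square $L_j^2$. By assumption these classes form finitely many $G$-orbits. The stabiliser of $L_j$ in $O^+$ is finite, so the cells contained in $\Nef(X)$ also form finitely many $G$-orbits. We take for $\Pi$ the convex hull of a set of representatives.
\end{proof}

To deal with singular surfaces, we need to descend along birational morphisms (compare \cite[Lemma~3.4]{Tot}). For a nef class $x$ on a surface, let $\Null(x)$ be the set of curves $C$ with $x\cdot C=0$. If $\Pi'$ is a convex cone of nef classes, then $\Null(x)$ is the same for all $x$ in the relative interior of $\Pi'$. We denote this set by $\Null(\Pi')$.

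\begin{lemma}\label{lem:descent}
Let $\pi\colon X\to Y$ be a birational morphism of normal projective surfaces, and let $\Delta$ be an $\R$-divisor on $X$. If $\Aut(X,\Delta)$ is of polyhedral type, then so is $\Aut(Y,\pi_*\Delta)$.
\end{lemma}

\begin{proof}
Identify $N^1(Y)_\R$ with a rational subspace $V$ of $N^1(X)_\R$, so that $\Nef(Y)=V\cap\Nef(X)$. Let $E$ be the set of curves contracted by $\pi$. An element of $G=\Aut(X,\Delta)$ preserving $E$ descends to an element of $\Aut(Y,\pi_*\Delta)$, and in particular it preserves $V$.

By Theorem~\ref{thm:Loo}, we have $\Nef^+(X)=G\cdot\Pi$ for a rational polyhedral cone $\Pi$. For each face $\Pi'$ of $\Pi$ such that $\Null(\Pi')$ is a $G$-translate of $E$, choose $g_{\Pi'}\in G$ with $g_{\Pi'}\Null(\Pi')=E$. Let $\Pi_Y\subset\Nef(Y)$ be the convex hull of the finitely many rational polyhedral cones $V\cap g_{\Pi'}\Pi'$.

A class $x\in\Amp(Y)$ belongs to $\Nef^+(X)$, so it lies in the relative interior of $g\Pi'$ for some $g\in G$ and some face $\Pi'$. Then $g\Null(\Pi')=\Null(x)=E$. Hence $gg_{\Pi'}^{-1}$ preserves $E$, and $x\in gg_{\Pi'}^{-1}\,\Pi_Y$.
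\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
If $Y$ is smooth, both statements follow from Propositions~\ref{prop:finite} and~\ref{prop:criterion} and Theorem~\ref{thm:Loo}. In general, the crepant boundary on the minimal resolution of $Y$ is effective. So the two propositions apply to the resolution, and we conclude with Lemma~\ref{lem:descent} and Theorem~\ref{thm:Loo}.
\end{proof}

\subsection{Calabi--Yau pairs}\label{sec:CY}

In this section, $(X,\Delta)$ is a terminal model of a klt Calabi--Yau pair of dimension two over $k$. Thus $X$ is smooth, $\Delta$ has coefficients in $[0,1)$, and $-K_X\equiv\Delta$. Let $\Delta=P+N$ be the Zariski decomposition. The divisors $P$ and $N$ are effective, $P$ is nef, the support of $N$ is negative definite, and $P\cdot N=0$.

\begin{lemma}\label{lem:rigid}
Assume that $P=0$. Then either $\Delta=0$ or $X$ is rational. Moreover, $\Aut(X,\Delta)=\Aut(X)$, and $(X,\Delta)$ satisfies the assumptions of Theorem~\ref{thm:pol}.
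\end{lemma}

\begin{proof}
If $\Delta=0$, then $K_X$ is numerically trivial, hence torsion by the classification of surfaces, and we are done. So assume that $\Delta\neq0$. Since $\Delta$ is the negative part of $-K_X$, it is a $\Q$-divisor preserved by $\Aut(X)$.

Let $D\neq0$ be a reduced divisor contained in the support of $\Delta$. Write $D-\Delta=A-A'$, where $A$ is effective with the same support as $D$, and $A'$ is effective with no component in common with $D$. This is possible because the coefficients of $\Delta$ are less than $1$. Then
\[
(K_X+D)\cdot A=A^2-A'\cdot A<0.
\]
So some component $C$ of $D$ satisfies $2p_a(C)-2+C\cdot(D-C)=(K_X+D)\cdot C<0$. This means that $C$ is a smooth rational curve and $C\cdot(D-C)\leq1$. By induction on the number of components of $D$, the support of $\Delta$ is a simple normal crossing union of smooth rational curves.

As $-K_X\equiv\Delta$ is effective and non-zero, $X$ is ruled. A general fibre of a ruling has intersection $2$ with $\Delta$, so a rational curve dominates the base. Hence $X$ is rational, and $K_X+\Delta\equiv0$ implies $K_X+\Delta\sim_\Q0$.
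\end{proof}

\begin{proposition}\label{prop:orbits}
For every $d$, the ample classes $L\in N^1(X)$ with $L^2\leq d$ form finitely many $\Aut(X,\Delta)$-orbits.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basic}, these classes satisfy $P\cdot L\leq\Delta\cdot L\leq3d$. There are three cases.

\medskip\noindent
\textbf{Case 1:} $P^2>0$.

\medskip\noindent
By the Hodge index theorem, the set $\{x\in\overline{\mathcal{C}}\mid P\cdot x\leq3d\}$ is compact. So there are only finitely many classes $L$.

\medskip\noindent
\textbf{Case 2:} $P\neq0$ and $P^2=0$.

\medskip\noindent
Apply Theorem~\ref{thm:abundance} to $\Delta+\epsilon P$ for small $\epsilon>0$. We get a morphism $\varphi\colon X\to B$ onto a smooth curve, with $\varphi_*\cO_X=\cO_B$, such that $P$ is numerically a positive multiple of the fibre class $F$. Since $\Delta\cdot P=0$, the divisor $\Delta$ is vertical and $K_X\cdot F=0$. So the geometric generic fibre of $\varphi$ is either a smooth curve of genus one or a cuspidal rational curve of arithmetic genus one \cite[Chapter~7]{Bad}.

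Let $V\subset N^1(X)_\Q$ be spanned by the components of the fibres, and let $M=V^\perp\cap N^1(X)$. By Zariski's lemma, $V\cap V^\perp=\Q F$.

\begin{claim}\label{claim:MW}
There is a subgroup $M'\leq M$ of finite index with the following property. For each $D\in M'$, some $g_D\in\Aut(X,\Delta)$ fixes $V$ pointwise and satisfies $g_D^*L-L+(L\cdot F)D\in\Q F$ for all $L\in N^1(X)$.
\end{claim}

\noindent
Let $\widetilde{M}$ be the group of divisors whose class lies in $M$. They have degree zero on the generic fibre. In the cuspidal case, $\Pic^0$ of the generic fibre embeds in an additive group, so it is killed by $p$. Hence $M\subset V\cap V^\perp=\Q F$, and we take $M'=M$ and $g_D=\mathrm{id}$.

In the smooth case, each $D\in\widetilde{M}$ acts on the generic fibre by a translation $g_D$. It extends to an automorphism, over $B$, of the relatively minimal model $X_0$ of $\varphi$. The image $\Delta_0$ of $\Delta$ in $X_0$ is vertical, so it is preserved by $g_D$ for all $D$ in a subgroup of finite index. The morphism $(X,\Delta)\to(X_0,\Delta_0)$ is crepant, because both log canonical divisors are numerically trivial. So such a $g_D$ preserves discrepancies. Since $(X,\Delta)$ is terminal, the curves of $X$ are exactly the divisorial valuations of discrepancy $\leq0$. Therefore neither $g_D$ nor its inverse contracts a curve of $X$, and $g_D\in\Aut(X,\Delta)$.

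After passing to a further subgroup of finite index, $g_D$ preserves each component of the finitely many reducible fibres, so it fixes $V$ pointwise. Let $M'$ be the image of this subgroup in $M$. The divisor $g_D^*L-L+(L\cdot F)D$ is linearly trivial on the generic fibre, so its class lies in $V$. It is also orthogonal to $V$, so it lies in $\Q F$. This proves the claim.

\medskip\noindent
For the ample classes under consideration, $L\cdot F$ is bounded, and $0<L\cdot C\leq L\cdot F$ for each component $C$ of a fibre. So there are finitely many possibilities for $L^2$ and for the linear form that $L$ defines on $V$. Fix both. The remaining classes lie in a single coset of $M$. By Claim~\ref{claim:MW}, their images modulo $\Q F$ fall into finitely many orbits. Finally, such a class is determined by its image modulo $\Q F$, because $(L+\lambda F)^2=L^2+2\lambda\,L\cdot F$.

\medskip\noindent
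\textbf{Case 3:} $P=0$.

\medskip\noindent
By Lemma~\ref{lem:basic}, a fixed multiple of each of our classes is very ample. The conclusion follows from Lemma~\ref{lem:rigid} and Theorem~\ref{thm:pol}.
\end{proof}

It remains to compare $\Nef^+$ with $\Nef^e$.

\begin{lemma}\label{lem:effective}
Every nef divisor $D$ on $X$ is numerically equivalent to an effective $\Q$-divisor.
\end{lemma}

\begin{proof}
We may assume that $D\not\equiv0$. For $m\geq1$, the divisor $K_X-mD$ is negative on ample classes, so $h^2(mD)=0$ and
\[
h^0(mD)\geq\chi(\cO_X)+\tfrac12(m^2D^2+m\,\Delta\cdot D).
\]
We are done unless $D^2=\Delta\cdot D=0$ and $\chi(\cO_X)\leq0$. In this situation $P\cdot D=0$. If $P\neq0$, then $D$ is numerically a positive multiple of $P$ by the Hodge index theorem.

If $P=0$, then Lemma~\ref{lem:rigid} and the classification of surfaces show that $X$ is abelian, hyperelliptic or quasi-hyperelliptic. In the last two cases, $X$ has Picard number two and carries two fibrations \cite{BM}, whose fibres span the two isotropic rays. If $X$ is abelian, then $\chi(D)=0$, so the group of translations preserving $\cO_X(D)$ has positive dimension \cite[\S16]{Mum}. It is not all of $X$, as $D\not\equiv0$. So it contains an elliptic curve $E$, and $D\cdot E=0$. Then $D$ is numerically a positive multiple of $E$.
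\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Denote the given pair by $(Y,\Delta_Y)$, and let $\pi\colon(X,\Delta)\to(Y,\Delta_Y)$ be a terminal model. By Propositions~\ref{prop:orbits} and~\ref{prop:criterion}, the group $\Aut(X,\Delta)$ is of polyhedral type. By Lemma~\ref{lem:descent}, so is $\Aut(Y,\Delta_Y)$. Theorem~\ref{thm:Loo} gives a rational polyhedral fundamental domain on $\Nef^+(Y)$.

We check that $\Nef^+(Y)=\Nef^e(Y)$, using that $Y$ is $\Q$-factorial. If $x$ is a rational nef class on $Y$, then $\pi^*x$ is represented by an effective $\Q$-divisor $D$ by Lemma~\ref{lem:effective}, and $x\equiv\pi_*D$. Conversely, let $x$ be a nef class in the cone spanned by curves $C_1,\dots,C_l$. The nef classes in this cone are cut out by the inequalities $y\cdot C_i\geq0$. So they form a rational polyhedral cone, and $x\in\Nef^+(Y)$.
\end{proof}

\subsection{Applications}\label{sec:appl}

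\paragraph{Contractions and negative curves.}
By a \emph{contraction} of $Y$ we mean a morphism $\varphi\colon Y\to Y'$ onto a projective variety with $\varphi_*\cO_Y=\cO_{Y'}$, taken up to isomorphism of the target. It is determined by the curves that it contracts.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We have seen that $G=\Aut(Y,\Delta)$ is of polyhedral type, so $G^*$ is finitely presented by Theorem~\ref{thm:Loo}. A fundamental domain has finitely many faces, so the sets $\Null(x)$ with $x\in\Nef^+(Y)$ form finitely many $G$-orbits. The curves contracted by a contraction form such a set: take for $x$ the pull-back of an ample divisor. If $C$ is a curve with $C^2<0$ and $A$ is an ample divisor, then $x=-(C^2)A+(A\cdot C)C$ is a rational nef class with $\Null(x)=\{C\}$.
\end{proof}

\paragraph{Back to the blow-up forest.}
Over an infinite field, the blow-up forest of the plane is not locally finite. Nevertheless, a Calabi--Yau surface only sees a finite part of it, up to projective transformations.

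\begin{corollary}
Let $X$ be a smooth rational surface over $k$ such that $(X,\Delta)$ is a klt Calabi--Yau pair for some $\Delta$. Up to the action of $\PGL_3(k)$, only finitely many configurations of proper or infinitely near points of $\p^2$ have a blow-up isomorphic to $X$.
\end{corollary}

\begin{proof}
Each such configuration is the set of points blown up by a contraction $X\to\p^2$. Contractions in the same $\Aut(X,\Delta)$-orbit blow up projectively equivalent configurations. We conclude by Corollary~\ref{cor:main}.
\end{proof}

\end{document}
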